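\documentclass[11pt,letterpaper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\load}{\mathrm{load}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\hmax}{h_{\max}}

\title{A Two-Thirds Power Additive Gap for Dynamic Storage Allocation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In \emph{dynamic storage allocation}, jobs with fixed time intervals and heights at most $\hmax$ must be given contiguous blocks of a memory that is as small as possible. The natural lower bound is the maximum load $L$. In 2003, Buchsbaum, Karloff, Kenyon, Reingold and Thorup proved that the optimum is at most $L+O((\hmax/L)^{1/7})L$, and that the exponent cannot be raised beyond $1/2$.

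We show that the right exponent is $1/3$, which improves both bounds. For $\hmax=1$, we give a deterministic polynomial time algorithm that uses memory $L+O(L^{2/3}\log L)$, and instances that need $L+\Omega(L^{2/3}/\log^2L)$. The algorithm resembles the \emph{2-stage packing} of Hoberg and Rothvoss for bin packing. Jobs go into \emph{lanes}, lanes go into \emph{pages} of a common height, and each stage reuses its own waste.
\end{abstract}

\section{Introduction}

\emph{Dynamic Storage Allocation} is the basic model of memory planning when the lifetimes of all objects are known in advance. It is $\mathbf{NP}$-hard and is listed as problem SR2 by Garey and Johnson~\cite{GJ79}. The input is a set $J$ of $n$ \emph{jobs}. Job $j$ has a height $h_j>0$ and is \emph{alive} during a nonempty interval $I_j=[a_j,b_j)$. An \emph{allocation} chooses addresses $y_j\ge0$ so that the rectangles $I_j\times[y_j,y_j+h_j)$ are pairwise disjoint. Its \emph{size} is $\max_j(y_j+h_j)$, and $OPT$ is the smallest possible size. We write
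\[
 \load_J(t):=\sum_{j:\,t\in I_j}h_j,\qquad L:=\max_t\load_J(t),\qquad \hmax:=\max_jh_j .
\]
If jobs could be moved or split, memory $L$ would be enough. Thus $OPT-L$ is the fragmentation that even perfect foresight cannot avoid.

The early algorithms were all analyzed against $L$. Kierstead obtained the first constant factor~\cite{Kie88} and then the bound $OPT\le6L$~\cite{Kie91}. Gergov lowered this to $5L$~\cite{Ger96} and later to $3L$~\cite{Ger99}. There is also a large literature on neighboring models. See \cite{Rob74,BCF26} for online allocation, \cite{Jin26} for allocation with relocation, and \cite{MW20} for the version in which one selects a most profitable subset of the jobs.

Buchsbaum, Karloff, Kenyon, Reingold and Thorup~\cite{BKKRT04} discovered that fragmentation is a lower order term when the jobs are small. They proved
\begin{equation}\label{eq:old}
 OPT\le L+O\big((\hmax/L)^{1/7}\big)\cdot L
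\end{equation}
and derived a $(2+\varepsilon)$-approximation for general instances. For every $\varepsilon>0$ they also constructed instances with $OPT\ge L+\Omega((\hmax/L)^{1/2+\varepsilon})\cdot L$. For $\hmax=1$, this places the worst additive gap between roughly $L^{1/2}$ and $L^{6/7}$. To our knowledge, neither bound has been improved since.

The method behind \eqref{eq:old} is \emph{boxing}. Jobs of nearly equal height are put into taller boxes, and this is repeated until all boxes have the same height. The boxes can then be allocated without loss by coloring an interval graph. The empty space in a box is only offered to jobs of the height class for which the box was made.

A related idea appears in the work of Hoberg and Rothvoss~\cite{HR17} on bin packing. They lowered the additive gap of the Gilmore--Gomory LP to $O(\log OPT)$, after the $O(\log^2OPT)$ bound of Karmarkar and Karp~\cite{KK82} and an intermediate result of Rothvoss. Their new device is a layer of \emph{containers} between the items and the bins. The containers are shaped to make the second stage cheap, and the losses of both stages are tracked together. Items of size about $\sigma$ are glued into containers that are $\sigma^{-1/4}$ times larger, at a cost that is summable over all size classes. Our algorithm has a similar intermediate layer, and we use this gluing schedule to remove very small heights. We do not need their discrepancy rounding, because our final rounding step is interval coloring, which is exact.

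\subsection{Our contribution}

We determine the worst additive gap up to logarithmic factors. The upper bound is algorithmic.

\begin{theorem}\label{thm:upper}
For every instance of Dynamic Storage Allocation, a deterministic polynomial time algorithm finds an allocation of size at most
\[
 L+O\Big(L^{2/3}\,\hmax^{1/3}\,\log\frac{2L}{\hmax}\Big).
\]
\end{theorem}

\begin{theorem}\label{thm:lower}
For every sufficiently large integer $L$ there is an instance with maximum load $L$, with $O(L\log^2L)$ jobs and with all heights in $[\frac12,1]$, for which
\[
 OPT\ge L+\Omega\Big(\frac{L^{2/3}}{\log^2L}\Big).
\]
\end{theorem}

So the best possible exponent in \eqref{eq:old} is $1/3$, up to lower order terms. Equivalently, memory $(1+\varepsilon)L$ always suffices if $\hmax\le c\,\varepsilon^3L/\log^3(1/\varepsilon)$, and it can fail for $\hmax=O(\varepsilon^3L\log^6(1/\varepsilon))$. The previous sufficient condition was $\hmax\le c\,\varepsilon^7L$. The additive term in Theorem~\ref{thm:upper} does not depend on the number of jobs or on the smallest height.

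Several ingredients of the algorithm go back to \cite{BKKRT04}: boxes of a common height, setting aside the jobs that start first or end last, cutting the other jobs into strips by their endpoints, and reusing empty space within a height class. Our groups of geometrically growing size are in the spirit of \cite{KK82}. The main new point is to shape the first stage so that the waste of the second stage consists of few contiguous holes, which jobs of \emph{any} height can refill.

Two questions remain. The bounds differ by a factor of $\log^3(L/\hmax)$. Also, Theorem~\ref{thm:lower} limits guarantees relative to $L$ and makes no claim about the hardness of approximating $OPT$.

\section{Packing in two stages}\label{sec:stages}

Scale the heights so that $\hmax=1$. Logarithms are to base $2$, and constants in $O(\cdot)$ are absolute. For a set $X$ of jobs, $h(X)$ is its total height.

A \emph{container} has an interval and a height, just like a job. Its rectangle holds a possibly empty set of jobs, placed disjointly and with their intervals unchanged. We say that $J$ is \emph{packed into} a set $J'$ of containers if each job lies in one of them. An allocation of $J'$ then gives an allocation of $J$ of no larger size, and $\load_J\le\load_{J'}$ pointwise. Containers can themselves be packed into containers.

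We begin with two reductions. The first removes very small heights and is proved in Appendix~A.

\begin{lemma}\label{lem:tiny}
Let $L$ be at least a large enough constant. Let $J$ have heights at most $1$ and maximum load at most $L$. Then $J$ can be packed into at most $|J|$ containers with heights in $[\frac12L^{-4},1]$ and maximum load at most $L+O(1)$. The running time is polynomial in the input size and in $1/\min_jh_j$.
\end{lemma}

The second is the standard reason to aim for a common height.

\begin{lemma}\label{lem:color}
If all jobs have the same height $K$, then an allocation whose size equals the maximum load can be found in polynomial time.
\end{lemma}
\begin{proof}
Go through the jobs by increasing left endpoint. Give each the lowest address in $\{0,K,2K,\dots\}$ that is free when it starts. If it receives the address $iK$, then at least $i+1$ jobs are alive at that moment.
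\end{proof}

We use two kinds of containers. A \emph{lane} holds jobs of its own height, one after another. It is \emph{idle} at time $t$ if it is alive but none of its jobs is. A \emph{page} is a container of height $K$, where $K$ is a parameter. A \emph{run} is a set of lanes with a common left endpoint, and it is alive when at least one of its lanes is.

For an example, take three unit jobs with intervals $[0,9)$, $[1,6)$ and $[2,4)$. We put them into the lanes $[0,9)$, $[0,6)$ and $[0,4)$, which form a run. A further unit job with interval $[0,1)$ fits into an idle lane at no cost. Now stack the lanes in a page of height $4$, with the longest at the bottom. At every time, the unused addresses of the page form a single interval. During $[6,9)$ it has length $3$, and jobs of arbitrary heights that live in this period can fill it up to a loss of less than $1$. So the idle space in lanes is scattered and serves one height only, while the space above a run is contiguous and serves all heights.

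We now describe the instances on which we can organize this reuse. A \emph{clique} is a set $Q$ of jobs that are all alive at some common time. The union of their intervals is an interval, denoted by $\spn(Q)$. The \emph{left order} of $Q$ sorts by increasing left endpoint, and the \emph{right order} sorts by decreasing right endpoint. Ties are broken in a fixed way.

\begin{observation}\label{obs:prefix}
Let all jobs of $Q$ be alive at time $c$, and let $j\in Q$ be alive at time $t$. If $t\le c$, then all predecessors of $j$ in the left order are alive at $t$. If $t\ge c$, then all predecessors of $j$ in the right order are alive at $t$.
\end{observation}

A set of jobs is \emph{nested} if it comes with a partition into cliques $Q_1,Q_2,\dots$ such that, for $i<i'$, no endpoint of a job of $Q_i$ lies in the interior of $\spn(Q_{i'})$. The following is immediate.

\begin{observation}\label{obs:static}
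In a nested set, let $[a,b)$ be an interval whose two endpoints are endpoints of jobs in $Q_1\cup\dots\cup Q_{i-1}$. Then $[a,b)$ either contains $\spn(Q_i)$ or is disjoint from it.
\end{observation}

Hence, if we process the cliques in order and never introduce new endpoints, everything built so far is constant on the span of the current clique. A variant of the classical interval tree shows that few nested sets are needed, regardless of $n$.

\begin{lemma}\label{lem:nested}
If at most $\omega$ jobs are alive at any time, then the jobs can be partitioned in polynomial time into at most $2\log(2\omega+1)+2$ nested sets.
\end{lemma}
\begin{proof}
We build finite sets of times $\emptyset=G_0\subseteq G_1\subseteq\cdots$ and sets of jobs $J_0=\emptyset,J_1,J_2,\dots$. In round $i\ge1$, obtain $G_i$ from $G_{i-1}$ by adding all endpoints of the jobs in $J_{i-1}$ and one interior point of some unassigned job. Then assign to $J_i$ all unassigned jobs that have a point of $G_i$ in their interior. Every round assigns a job, so there are at most $n$ rounds.

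Call the components of $\mathbb R\setminus G_{i-1}$ the \emph{cells} of round $i$. The interior of each job in $J_i$ lies in one cell. Fix a cell $D$. Every job of $J_{i-1}$ has a point of $G_{i-1}$ in its interior. If it has an endpoint in $D$, then it has only one there, and it is alive at one of the two boundary points of $D$. Hence $D$ contains at most $2\omega+1$ points of $G_i$.

Number these points $1,2,\dots$ from left to right. Give a point the \emph{rank} $\nu$ if its number is an odd multiple of $2^\nu$. Then $\nu\le\log(2\omega+1)$, and between two points of $D$ of equal rank there is a point of higher rank. Attach each job of $J_i$ to the unique point of highest rank in its interior. The jobs of $J_i$ attached to one point form a clique, which we label with $(i\bmod2,\nu)$.

We claim that the cliques with a given label, sorted by round, form a nested set. Two such cliques of the same round lie in different cells, or they are separated by a point of higher rank that is interior to none of their jobs. In both cases their spans have disjoint interiors, which gives the condition. For cliques of rounds $i<i'$ we have $i'\ge i+2$. The endpoints of the first belong to $G_{i+1}\subseteq G_{i'-1}$, and the interior of the span of the second avoids $G_{i'-1}$.
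\end{proof}

The rest of the upper bound rests on the following statement.

\begin{theorem}\label{thm:pages}
Let $K\ge4$ be an integer, let $L\ge1$ and $0<\delta\le1$, and put $\lambda:=\lceil\log(2L/\delta)\rceil$. Let $J$ have heights in $[\delta,1]$ and maximum load at most $L$. Then $J$ can be packed into a set $\mathcal P$ of at most $|J|$ pages of height $K$ such that, at all times $t$,
\[
 \load_{\mathcal P}(t)\le\Big(1+O\Big(\frac1K\Big)\Big)\load_J(t)+O(K^2\lambda^3).
\]
The running time is polynomial in the input size, $K$ and $1/\delta$.
\end{theorem}

The algorithm treats each nested set separately, in two steps.
\begin{enumerate}
\item[(I)] \emph{Forming the runs.} We pack the jobs into lanes and group the lanes into runs. Every clique gets $O(K\lambda)$ runs, and at any time there is only one live run per $\Omega(K)$ units of load.
\item[(II)] \emph{Filling the pages.} We pack the lanes into pages. A run creates only $O(1)$ holes, and later cliques fill each hole up to a loss of $O(1)$.
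\end{enumerate}
Apart from logarithms, the total loss is $L/K+K^2$, and this is where the exponent $2/3$ comes from.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Jobs of height below $1/n$ have total height at most $1$, so we stack them on top of the final allocation. We use $L$ only as an upper bound on the load. Since $L\ge\hmax=1$, we may therefore assume that $L$ exceeds any fixed constant.

Apply Lemma~\ref{lem:tiny}. Then apply Theorem~\ref{thm:pages} to the resulting containers, with $\delta=\frac12L^{-4}$ and $K=\Theta(L^{1/3}/\log L)$. Here $\lambda=O(\log L)$, so the pages have maximum load at most
\[
 L+O\Big(\frac LK+K^2\log^3L\Big)=L+O(L^{2/3}\log L).
\]
Allocate them with Lemma~\ref{lem:color}. As $L=O(n)$, all steps take polynomial time.
\end{proof}

Step (I) is carried out in Section~\ref{sec:runs} and step (II) in Section~\ref{sec:pages}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and can be read on its own.

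\section{Forming the runs}\label{sec:runs}

Throughout this section, $K,L,\delta,\lambda$ are as in Theorem~\ref{thm:pages}, and $J$ is a nested set with heights in $[\delta,1]$ and maximum load at most $L$.

First round every height up to the next number of the form $(1+\frac1K)^{-i}$ with $i\in\mathbb Z_{\ge0}$. This raises the load by a factor of at most $1+\frac1K$. Since $(1+\frac1K)^K\ge2$, at most $K\lambda$ different heights remain. We work with the rounded heights until Lemma~\ref{lem:runs}. Each clique $Q$ satisfies $h(Q)\le2L\le2^\lambda$ and $|Q|\le L/\delta\le2^{\lambda-1}$.

Put $T:=K^2\lambda$. In each clique $Q$, take the shortest prefix of the left order that has total height at least $T$, and do the same for the right order. The union of these prefixes is the \emph{rim} of $Q$. If $h(Q)<T$, the rim is all of $Q$. The other jobs form the \emph{core}. The rim has total height at most $2T+2$. By Observation~\ref{obs:prefix}, we have $\load_Q(t)\ge T$ whenever a core job is alive at $t$. This load will pay for the runs of the core.

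We use one operation repeatedly. To \emph{align} a subset of a clique, we give each of its jobs a new lane, which starts at the smallest left endpoint in the subset and ends when the job ends. These lanes form a run. Suppose that we cut a set of jobs into blocks that are consecutive in the left order, and align each block. Then at any time at most one block has idle lanes, because such a block has a job that has started and a job that has not.

\begin{lemma}[Core]\label{lem:core}
The core of a clique $Q$ can be packed into at most $K\lambda$ runs. At every time $t$, their idle lanes have total height at most $\frac2K\load_Q(t)$, and at most $\frac1K\load_Q(t)$ of the runs are alive.
\end{lemma}
\begin{proof}
For a core job $j$, let $w_j$ be the total height of its predecessors in the left order of $Q$. Then $T\le w_j<2^\lambda$. Divide the core into blocks according to the value of $\lfloor\log_{1+1/K}w_j\rfloor$, and align each block. There are at most $K\lambda$ blocks.

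Suppose that a block has an idle lane at time $t$, and let $j$ be its first job. The block has total height at most $w_j/K+1\le2w_j/K$. Some job of $Q$ has not yet started at time $t$, while $j$ has. So $j$ and all its predecessors are alive, and $\load_Q(t)\ge w_j$. This proves the bound on the idle lanes.

If one of the lanes is alive at $t$, then so is its own job or the first job of its block. Hence $\load_Q(t)\ge T$, and the number of runs is at most $K\lambda=T/K\le\load_Q(t)/K$.
\end{proof}

The rim may be too light to pay for anything, so we treat its heights separately and keep the idle lanes for later cliques. For a height $h$, put $k:=\lceil K/h\rceil$. Then $K\le kh\le K+1$.

\begin{lemma}[Grouping]\label{lem:group}
Let $X$ be a nonempty subset of a clique of $J$, all of whose jobs have height $h$. Then $X$ can be packed into at most $2+|X|/k$ runs of lanes of height $h$, all contained in $\spn(X)$. At every time, at most $\lambda k$ of the lanes are idle, and the number of live runs is at most $2/k$ times the number of live lanes.
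\end{lemma}
\begin{proof}
Sort $X$ in the right order. Group $0$ consists of the first $k$ jobs. For $q\ge1$, group $q$ consists of the jobs in positions $2^{q-1}k+1,\dots,2^qk$. The last group may be incomplete. Since $|X|\le2^{\lambda-1}$, there are at most $\lambda$ groups.

For group $0$, create a run of exactly $k$ lanes with interval $\spn(X)$, some of which may stay empty. Cut every other group, in the left order, into blocks of $k$ jobs, and align each block. Only the last block of the last group can have fewer than $k$ jobs. This gives the bound on the number of runs. Each group has at most $k$ idle lanes at any time.

For the last statement, let $c$ be a common time of $X$, and let $t\in\spn(X)$. The run of group $0$ is alive at $t$ with all its $k$ lanes. If $t\le c$, then a live run has all its lanes alive. So $e$ live runs have at least $\max\{1,e-1\}\cdot k\ge ek/2$ live lanes. If $t>c$, let $q$ be the last group with a live lane. The case $q=0$ is clear. For $q\ge1$, all $2^{q-1}k$ lanes of the earlier groups are alive, while groups $0,\dots,q$ have at most $2^q$ runs.
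\end{proof}

Applying Lemma~\ref{lem:group} to every rim would let the idle lanes pile up. We prevent this by filling old lanes first, using the jobs that reach farthest.

\begin{lemma}[Forming the runs]\label{lem:runs}
The nested set $J$ can be packed into a nested set $J'$ of lanes of height at most $1$, with each clique of $J'$ partitioned into runs, such that:
\begin{enumerate}
\item[(A)] Every clique of $J'$ has at most $6K\lambda$ runs.
\item[(B)] For all $t$, $\load_{J'}(t)\le(1+O(\frac1K))\load_J(t)+O(K^2\lambda^2)$, where $\load_J$ refers to the original heights.
\item[(C)] At every time $t$, at most $\frac3K\load_{J'}(t)$ runs are alive.
\end{enumerate}
\end{lemma}
\begin{proof}
Process the cliques of $J$ in order, and let $Q$ be the current one. Pack its core by Lemma~\ref{lem:core}. The lanes created for rims are called \emph{rim lanes}.

Now fix a height $h$. By Observation~\ref{obs:static}, the set of idle rim lanes of height $h$ is the same at all times in $\spn(Q)$. Let $F$ be their number. Among the rim jobs of $Q$ of height $h$, select the first $\lfloor F/2\rfloor$ in the left order and the first $\lfloor F/2\rfloor$ in the right order, or all of them if there are fewer. Put the selected jobs into distinct idle rim lanes. If the set $X$ of the remaining ones is nonempty, pack it by Lemma~\ref{lem:group}.

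Every lane created for $Q$ contains the interval of some job of $Q$, and its endpoints are endpoints of jobs of $Q$. So these lanes form a clique, and the resulting cliques are nested.

We claim that after each step, at most $2\lambda k$ rim lanes of height $h$ are idle at any time $t$. If no new rim lane of height $h$ is alive at $t$, the number has not increased. Otherwise $t\in\spn(X)$, so some job of $X$ is alive at $t$. By Observation~\ref{obs:prefix}, at least $\lfloor F/2\rfloor$ selected jobs are alive as well. By induction, the number of idle lanes is then at most $\lceil F/2\rceil+\lambda k\le2\lambda k$.

Summing over the heights, the idle rim lanes have total height at most $K\lambda\cdot2\lambda(K+1)$ at any time. Together with Lemma~\ref{lem:core} and the initial rounding, this gives (B).

A clique gets at most $K\lambda$ runs for its core. Since $kh\ge K$, it gets at most $2K\lambda+(2T+2)/K$ runs for its rim. This gives (A).

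Finally, at most $\frac1K\load_{J'}(t)$ core runs are alive at $t$ by Lemma~\ref{lem:core}. At most $\frac2K\load_{J'}(t)$ rim runs are alive by Lemma~\ref{lem:group} and $kh\ge K$. This gives (C).
\end{proof}

\section{Filling the pages}\label{sec:pages}

From now on the contents of the lanes play no role, and different heights are mixed freely. We again fill old space first. This time we must control the number of holes as well as their total length.

\begin{lemma}\label{lem:fill}
Let $J'$ be a nested set of lanes of height at most $1$, in which every clique is partitioned into at most $R$ runs. Let $\rho(t)$ be the number of runs alive at $t$. Then $J'$ can be packed into pages of height $K\ge4$ such that the number $N(t)$ of pages alive at $t$ satisfies
\[
 (K-2)\,N(t)\le\load_{J'}(t)+4\rho(t)+2B,\qquad\text{where } B:=(2R+1)K+1 .
\]
\end{lemma}
\begin{proof}
We process the cliques in order. During the construction, $N(t)$ and $\rho(t)$ count only the pages and runs handled so far. A \emph{hole} at time $t$ is a maximal interval of addresses, inside a page alive at $t$, that no live lane covers. Let $\Phi(t)$ be the total length of the holes, and put $H(t):=N(t)+2\rho(t)$. We maintain two invariants for all $t$:
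\begin{enumerate}
\item[(i)] There are at most $H(t)$ holes at time $t$.
\item[(ii)] $\Phi(t)\le2H(t)+2B$.
\end{enumerate}
At the end, $K\cdot N(t)=\load_{J'}(t)+\Phi(t)$, so (ii) implies the lemma.

\emph{The construction.} Let $Q$ be the current clique. All earlier pages will have their endpoints among those of earlier lanes. So by Observation~\ref{obs:static}, the holes and the values $\Phi=\Phi(t)$ and $H=H(t)$ are the same for all $t\in\spn(Q)$.

List $Q$ run by run, and sort each run by decreasing right endpoint. We call this the \emph{run order}. At any time, the live lanes of a run form a prefix of that run. This remains true in every subsequence.

Put $A:=\frac12\max\{0,\Phi-H\}$. Take the longest prefix of the left order of $Q$ that has total height at most $A$, and do the same for the right order. Let $Y$ be the union of these two prefixes, and let $X:=Q\setminus Y$.

Place $Y$ into the holes, in run order, by Next Fit. That is, stack lanes without gaps from the bottom of the current hole, and move to the next hole when a lane does not fit. Less than $1$ is left unused in every hole that we leave. If we ran out of holes, then by (i) we would already have placed height at least $\Phi-H\ge h(Y)$, which is impossible while a lane of $Y$ is unplaced. So all of $Y$ fits.

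Place $X$ into new pages, also in run order and by Next Fit. The interval of a new page is the span of its lanes. Every new page except the last holds total height more than $K-1$.

Nothing changes outside $\spn(Q)$, so fix $t\in\spn(Q)$. Let $p$ be the number of new pages alive at $t$, and let $e$ be the number of runs of $Q$ alive at $t$. The new value of $H(t)$ is $H+p+2e$.

\emph{Invariant (i).} Regard each of the $p$ new pages as one additional hole, and then insert the lanes of $Q$ that are alive at $t$. Within each hole, they form maximal blocks of consecutive live lanes. A block that starts at the bottom of its hole does not increase the number of holes. Any other block increases it by at most one. Such a block begins with a live lane whose predecessor in $Y$, or in $X$, is not alive. That lane must be the first of its run in this subsequence. Hence there are at most $e$ such blocks in $Y$ and at most $e$ in $X$. The number of holes grows by at most $p+2e$, as required.

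\emph{Invariant (ii).} If $p=0$, then $\Phi(t)$ has not increased and we are done. Otherwise some lane of $X$ is alive at $t$. By Observation~\ref{obs:prefix}, one of the two prefixes that make up $Y$ is entirely alive at $t$. Since $X\neq\emptyset$, maximality shows that this prefix has total height more than $A-1$. So the holes in the old pages now have total length at most
\[
 \Phi-A+1\le\tfrac12(\Phi+H)+1 .
\]
Now consider the $p$ new pages. In run order, $X$ switches between live and non-live lanes at most $2R$ times. So at most $2R$ pages hold lanes of both kinds. Apart from these and the last page, every new page alive at $t$ has less than $1$ unused. The new pages therefore contribute at most $p+(2R+1)K$. Using (ii) for the old values, the new value of $\Phi(t)$ is at most
\[
 \tfrac12(\Phi+H)+p+B\le\tfrac32H+p+2B\le2(H+p+2e)+2B .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pages}]
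At most $L/\delta$ jobs are alive at any time. So Lemma~\ref{lem:nested} splits $J$ into $O(\lambda)$ nested sets. For each such set $S$, apply Lemma~\ref{lem:runs} to obtain lanes $S'$, and then Lemma~\ref{lem:fill} with $R=6K\lambda$. By (C) and (B), the resulting pages have load
\begin{align*}
 K\cdot N(t)&\le\frac K{K-2}\Big[\Big(1+\frac{12}K\Big)\load_{S'}(t)+O(K^2\lambda)\Big]\\
 &\le\Big(1+O\Big(\frac1K\Big)\Big)\load_S(t)+O(K^2\lambda^2).
\end{align*}
Summing over the $O(\lambda)$ sets gives the bound. We discard the pages that contain no job of $J$, which leaves at most $|J|$ pages.

Each use of Lemma~\ref{lem:group} creates at most $\lceil K/\delta\rceil$ empty lanes, and the rounded heights have $O(K\log K\cdot\log(2/\delta))$ bits. All steps consist of sorting and greedy scans, so the running time is as claimed.
\end{proof}

\section{Forcing fragmentation}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. The instance has about $L^{2/3}$ types of jobs, and the type of a job consists of $O(\log L)$ bits. If the memory is nearly full, then an address tends to keep its type over time. We test every bit, and each test wastes space unless the addresses on which that bit equals $1$ form few intervals. But few intervals cannot separate all the types. The tests use an idea familiar from online lower bounds~\cite{Rob74}: request heights that fit badly into the existing gaps.

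Choose $M=2^m$ with $M^3\le L<8M^3$, and put $r:=3m+6$. The heights will be
\[
 \alpha_0:=1\qquad\text{and}\qquad\alpha_i:=1-2^{-i}\quad(1\le i\le r).
\]

\begin{lemma}\label{lem:remainder}
For every $s\in[\frac12,16M^3]$ there is an $i\in\{0,\dots,r\}$ such that any collection of disjoint intervals of length $\alpha_i$ inside an interval of length $s$ leaves length at least $\frac18$ uncovered.
\end{lemma}
\begin{proof}
Write $\{x\}$ for the fractional part of $x$. The uncovered length is at least $\alpha_i\{s/\alpha_i\}$. If $\{s\}\ge\frac14$, take $i=0$.

Otherwise put $x_i:=s/(2^i-1)$, so that $s/\alpha_i=s+x_i$ for $i\ge1$. We have $x_1\ge\frac12$, $x_r<\frac34$ and $x_{i+1}\ge x_i/3$. Hence the first $i$ with $x_i<\frac34$ has $x_i\ge\frac14$. For this $i$ we get $\{s/\alpha_i\}=\{s\}+x_i\ge\frac14$, and $\alpha_i\ge\frac12$.
\end{proof}

\paragraph{The instance.}
For each \emph{type} $(u,v)\in\{0,1\}^m\times\{0,1\}^m$ there are $M$ \emph{central} jobs of height $1$, all alive throughout $[-1,1)$. There are also $L-M^3$ \emph{permanent} jobs of height $1$, which are alive for the entire duration of the instance.

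At times $t\ge0$, the live jobs that are not permanent are divided into $M$ \emph{batches}, indexed by $v\in\{0,1\}^m$. Initially, batch $v$ consists of the $M^2$ central jobs whose type has second component $v$. To \emph{renew} a batch with height $\alpha$ at time $t$, we end all of its jobs at $t$ and start $\lfloor M^2/\alpha\rfloor$ jobs of height $\alpha$ at $t$. These jobs now form the batch.

There is one renewal at each of the times $1,2,\dots,z$, where $z:=m(r+1)M/2$. The renewals are arranged in \emph{phases} $d=1,\dots,m$, each with \emph{rounds} $i=0,\dots,r$. In round $i$ of phase $d$, every batch $v$ with $v_d=1$ is renewed once with height $\alpha_i$, in any order. All remaining jobs end at time $z+1$.

The negative times are the mirror image of this construction under $[a,b)\mapsto[-b,-a)$, with batches indexed by the first component $u$. In particular, $u$ determines the left endpoint of a central job and $v$ determines its right endpoint. In total there are $2m$ phases and $2z$ renewals. The number of jobs is at most $L+2z\cdot2M^2=O(L\log^2L)$.

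Every batch has total height in $(M^2-1,M^2]$. Hence the load lies in $(L-M,L]$ throughout $[-z-1,z+1)$, and it equals $L$ at time $0$.

\paragraph{The analysis.}
Fix an allocation of size $L+W$. We may assume that $W\le M^2$, so $L+W\le16M^3$. Put $\Delta:=W+M$. At every time in $[-z-1,z+1)$, the free addresses in $[0,L+W)$ have measure at most $\Delta$.

Consider a phase. The permanent jobs, and the jobs in batches that this phase does not renew, stay alive throughout the phase. Call them \emph{fixed}. A \emph{gap} of the phase is a maximal subinterval of $[0,L+W)$ that is not covered by fixed jobs and has length at least $\frac12$.

\begin{claim}\label{cl:gaps}
Every phase has at most $8(r+1)\Delta$ gaps.
\end{claim}
\begin{proof}
By symmetry, consider a phase at positive times. Right after the last renewal of round $i$, all live jobs that are not fixed have height $\alpha_i$, and each of them lies within one gap. Add up the free measure at these $r+1$ moments. The sum is at most $(r+1)\Delta$, and by Lemma~\ref{lem:remainder} every gap contributes at least $\frac18$.
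\end{proof}

Call an address \emph{stable of type $(u,v)$} if batch $v$ covers it at all times in $[0,z+1)$ and the mirrored batch $u$ covers it at all times in $[-z-1,0)$.

\begin{claim}\label{cl:stable}
All but at most $m(r+1)\Delta$ types have a stable address.
\end{claim}
\begin{proof}
Consider a renewal at a positive time, and an address that the batch covers just before the renewal but not just after it. No other job starts at this moment, so the address is free just after the renewal. Such addresses therefore have measure at most $\Delta$. The same holds at negative times, with time reversed.

An address covered by a central job of type $(u,v)$ is stable of that type unless it is lost in this way at some renewal. The lost addresses have total measure at most $2z\Delta=m(r+1)M\Delta$. The central jobs of each type cover measure $M$, and these sets are disjoint for different types. The claim follows.
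\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Cut $[0,L+W)$ into half-open intervals at both endpoints of all gaps of all $2m$ phases. By Claim~\ref{cl:gaps}, we obtain at most $32m(r+1)\Delta+1$ pieces.

Let $y$ and $y'$ be stable addresses of different types. The types differ in some bit, and by symmetry we may assume that $v_d=1$ for $y$ and $v'_d=0$ for $y'$. During phase $d$, the address $y$ is covered by jobs that are not fixed and have height at least $\frac12$, so it lies in a gap of this phase. The address $y'$ is covered by a fixed job, so it does not. Hence $y$ and $y'$ lie in different pieces.

There are $M^2$ types. With Claim~\ref{cl:stable} we conclude that
\[
 M^2-m(r+1)\Delta\le32m(r+1)\Delta+1 .
\]
Since $M>\frac12L^{1/3}$, it follows that
\[
 W\ge\frac{M^2-1}{33m(3m+7)}-M=\Omega\Big(\frac{L^{2/3}}{\log^2L}\Big).\qedhere
\]
\end{proof}

The instance uses only $O(\log L)$ different heights. They become integers after multiplication by $2^r=O(L)$.

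\appendix
\section*{Appendix A}

We prove Lemma~\ref{lem:tiny} with the gluing schedule of \cite{HR17}. The proof uses Theorem~\ref{thm:pages}, which does not depend on the lemma.

\begin{proof}
For $\sigma=2^{-\ell}$, the \emph{size class} $\sigma$ consists of the jobs with heights in $(\sigma/2,\sigma]$. We go through the classes with $\sigma\le L^{-4}$ in increasing order of $\sigma$, starting from the class of the smallest job. We maintain that the current instance has maximum load at most $2L$.

For class $\sigma$, put $K_\sigma:=2^{\lceil\ell/4\rceil}$. Then $4\le\sigma^{-1/4}\le K_\sigma\le2\sigma^{-1/4}$. Divide the heights in this class by $\sigma$, and apply Theorem~\ref{thm:pages} with $K=K_\sigma$, $\delta=\frac12$ and the load bound $2L/\sigma$. Since $L\le\sigma^{-1/4}$, we have $\lambda=O(\ell)$. Scale back, and replace the jobs of the class by the resulting pages. These have height $K_\sigma\sigma\le1$. They belong to a strictly larger class and are treated as jobs from now on. The number of jobs does not increase.

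At any time, this step raises the load by at most
\[
 O\Big(\frac{L}{K_\sigma}\Big)+O(\sigma K_\sigma^2\ell^3)
 =O\big(L\sigma^{1/4}+\sigma^{1/2}\log^3(1/\sigma)\big).
\]
Summed over all powers of two $\sigma\le L^{-4}$, this is bounded by an absolute constant. For large enough $L$, the load therefore stays at most $L+O(1)\le2L$, as required.

At the end, all heights exceed the largest power of two that is at most $L^{-4}$, and hence they exceed $\frac12L^{-4}$. A job that was never touched serves as its own container. There are $O(\log(2/\min_jh_j))$ steps, and every $K_\sigma$ is polynomial in $1/\min_jh_j$, which gives the running time.
\end{proof}

\end{document}
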